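\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mass}{\mathfrak{m}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Theta sums and Poissonian pair correlation for the fractional parts of $\alpha\sqrt{n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
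\maketitle

\begin{abstract}
We prove that the fractional parts of $\alpha\sqrt n$ have Poissonian pair correlation if and only if $\alpha^2$ is irrational. No Diophantine condition is needed. This settles, at the level of pair correlation, a question going back to Elkies and McMullen. The Poissonian limit was previously known only for almost every $\alpha$.

Square-root cancellation in the theta sums that govern the problem just fails to give the result. We obtain further cancellation between different theta sums by combining the factorisation of a typical integer with expansion in $\SL(2,\F_p)$ for many primes $p$ at once.
\end{abstract}

\section{Introduction}

Write $\mathbb{T}:=\R/\Z$ and $e(x):=e^{2\pi ix}$, and let $\|x\|$ be the distance from $x$ to $\Z$. A real sequence $(x_n)_{n\ge1}$ has \textit{Poissonian pair correlation} if, for every $s>0$,
\begin{equation}\label{PPC}
\lim_{N\to\infty}\frac1N\big|\{1\le n\ne n'\le N:\|x_n-x_{n'}\|\le \tfrac sN\}\big|=2s .
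\end{equation}
Independent uniform points of $\mathbb{T}$ have this property almost surely. We determine exactly which dilates of $\sqrt n$ share it.

\begin{theorem}\label{iff}
Let $\alpha>0$. The sequence $(\alpha\sqrt n)_{n\ge1}$ has Poissonian pair correlation if and only if $\alpha^2$ is irrational.
\end{theorem}

Elkies and McMullen \cite{EM} found that the gaps of $\sqrt n$ modulo $1$ have a non-exponential limit law, described by random affine lattices. El-Baz, Marklof and Vinogradov \cite{EMV} showed that (\ref{PPC}) nevertheless holds for $\sqrt n$ once the squares are deleted, and Pattison \cite{Pat} determined the pigeonhole statistics of $\sqrt n$. The homogeneous dynamics behind these results is available for $\alpha\sqrt n$ only when $\alpha^2$ is rational. The irrational case was raised in \cite{EM}, and its local statistics are conjectured to be Poissonian. The closest earlier result is that of Rudnick and Technau \cite{RuT}, who proved (\ref{PPC}) for Lebesgue almost every $\alpha$. Radziwi\l\l\ and Technau \cite{RaT} have announced an explicit $\alpha$ with Poissonian gaps along a subsequence of $N$. As far as we know, (\ref{PPC}) had not been established for any specific $\alpha$. Theorem \ref{iff} gives it for $2^{1/4}\sqrt n$ and $\pi\sqrt n$, and even when $\alpha^2$ is a Liouville number.

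\begin{remark}
For $\alpha n^{\theta}$ with a prescribed $\alpha$, (\ref{PPC}) was proved for $0<\theta<14/41$ by Lutsko, Sourmelidis and Technau \cite{LST}, and for $0<\theta<43/117$ by Radziwi\l\l\ and Shubin \cite{RS}, who identify $\theta=2/5$ as the limit of their method. See \cite{Shu} for a recent account. Those results hold for all $\alpha>0$. At $\theta=1/2$ any proof has to detect the arithmetic of $\alpha$.
\end{remark}

We prove a more precise statement, which allows a shift and records the times at which the two points appear.

\begin{theorem}\label{local}
Let $x_n:=\alpha\sqrt{n+b}$, where $\alpha>0$, $\alpha^2\notin\mathbb{Q}$ and $b\ge0$. For all bounded intervals $I,I'\subset[0,\infty)$ and $U\subset\R$,
$$
\lim_{N\to\infty}\frac1N\big|\{n\ne n':\ \tfrac nN\in I,\ \tfrac{n'}N\in I',\ x_{n'}-x_n\in\tfrac1NU+\Z\}\big|=|I|\,|I'|\,|U|.
$$
\end{theorem}

Following \cite{Pat}, let $S_N(x,s)$ be the number of $n\le sN$ with $x_n\in[x-\frac1{2N},x+\frac1{2N})+\Z$. The arrivals in a randomly placed pigeonhole then have the covariance of a Poisson process.

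\begin{corollary}\label{variance}
Let $(x_n)$ be as in Theorem \ref{local} and let $x$ be uniformly distributed on $\mathbb{T}$. For all $s,s'\ge0$, we have $\operatorname{Cov}\big(S_N(x,s),S_N(x,s')\big)\to\min(s,s')$ as $N\to\infty$.
\end{corollary}

\begin{remark}
For $\sqrt n$ the squares raise the limiting variance from $s$ to $2s$ (\cite{EMV}, \cite[Corollary 1.1]{Pat}). In \cite{Pat} the centre $x$ is restricted to the points $k/N$, a refinement which we do not treat. Our results concern second order statistics only, and the conjecture that the gaps are exponentially distributed remains open.
\end{remark}

\subsection{Theta Sums}

For $\tau$ in the upper half-plane $\mathbb{H}$ put
$$
\theta(\tau):=\sum_{k\in\Z}e(k^2\tau),\qquad \vartheta(\tau):=(\Im\tau)^{1/4}\theta(\tau),\qquad \hgt(\tau):=\max_{g\in\SL(2,\Z)}\Im g\tau .
$$
With this normalisation, square-root cancellation in $\theta$ means that $\vartheta$ is bounded. The analytic input for Theorem \ref{local} is the following estimate.

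\begin{theorem}\label{theta}
There is an absolute constant $c_0>0$ with the following property. Let $0<\kappa<\frac12$ and $H\ge3$, and let $\zeta=z+iy$ satisfy
\begin{equation}\label{hyp}
H\le|z|\le H^3,\qquad H^{-2}\le y\le1,\qquad \hgt(\zeta)\le H^{1-\kappa}.
\end{equation}
Then, for every $\omega\in\R$ and every interval $I\subset(H,2H]$,
$$
\sum_{h\in I}e(h\omega)\,\vartheta(\zeta/h)\ll_\kappa H(\log H)^{-c_0}.
$$
\end{theorem}

\begin{remark}
The involution $\tau\mapsto-1/(4\tau)$ takes the points $\zeta/h$ to the multiples of a single complex number. They are therefore relatives of the Kronecker sequences on closed horocycles studied by Marklof and Str\"ombergsson \cite{MS}.
\end{remark}

\subsection{Outline of Proof}

Put $M=\sqrt N$ and $\beta=\alpha^{-2}$. Poisson summation, used as in \cite{LST,RuT}, reduces Theorem \ref{local} to a bound of the shape
$$
\sum_{\ell,k,h\asymp M}e\big(\beta\ell^2k(k+h)/h\big)=o(M^{5/2}).
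$$
Square-root cancellation in $k$ would give exactly $M^{5/2}$. If $\beta$ is extremely close to a rational with small denominator, we estimate the sum using complete exponential sums. Otherwise Theorem \ref{theta} applies with $z\approx\beta\ell^2$ for most $\ell$. This is carried out in \S\ref{pairs}.

To prove Theorem \ref{theta}, we discard points high in the cusp (\S\ref{escape}) and write $h=pm$ with $p$ a small prime. Reducing $\zeta/m$ to a fundamental domain produces a vector $w(m)\in\Z^2$. Apart from the position of the reduced point and a phase independent of $p$, the value $\vartheta(\zeta/pm)$ is a mean zero function of $w(m)$ modulo $p$ (\S\ref{thetasec}). We must show that $w(m)$ is very rarely biased modulo many primes $p$ at once.

Suppose that $w(m)$ often lies in given sets $A_p$ for many $p$. Extract from $m$ a much larger prime $q$. Then $w(qm')=w(m')\gamma$ for a rational matrix $\gamma$ of height $q^{O(1)}$. Using two choices of $q$, we find that $w(m')$ often lies in the intersection of two translates of $A_p$. By expansion, this intersection is smaller than $A_p$ by a power of $p$. We repeat with ever larger primes, and after a bounded number of steps the sets are empty (\S\ref{expansion}).

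Extracting a small prime factor to create a bilinear sum is a well-known device; see \cite{BSZ}, and \cite{MR} for the use of several ranges of primes. Bourgain \cite{Bou} used expansion to bound intersections of M\"obius translates. Passing from characteristic zero to most primes is an idea found in \cite{BrG}, and Lemma \ref{aligned} is in the spirit of the separation of Hecke translates in \cite{BL}.

\section{The Theta Function}\label{thetasec}

In \S\S\ref{thetasec}--\ref{completing} we assume (\ref{hyp}), put $L:=\log H$, and take $H$ large in terms of $\kappa$. Implied constants may depend on $\kappa$. Vectors are rows, and $\dist$ is the hyperbolic distance. We use the following standard facts.

\begin{itemize}
\item Let $\Gamma$ be the group of $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL(2,\Z)$ with $c\equiv0$ and $d\equiv1\pmod4$. It surjects onto $\SL(2,\F_p)$ for every odd prime $p$. For $g\in\Gamma$,
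$$
\vartheta(g\tau)=\mathfrak j(g,\tau)\vartheta(\tau),\qquad \mathfrak j(g,\tau):=\Big(\frac cd\Big)\Big(\frac{c\tau+d}{|c\tau+d|}\Big)^{1/2},
$$
with the extended Jacobi symbol of \cite{Shi}. The factor $\mathfrak j$ is a cocycle of modulus one. Since $d\equiv1\pmod 4$, quadratic reciprocity gives $(\frac{pc}{d})=(\frac dp)(\frac cd)$ for odd primes $p\nmid d$.

\item For $\tau\in\mathbb{H}$ and positive integers $m$,
\begin{equation}\label{height}
\hgt(\tau/m)=\max_{(c,d)\in\Z^2\setminus\{0\}}\frac{m\Im\tau}{|c\tau+dm|^2}\le m\hgt(\tau).
\end{equation}
Also $\hgt(\tau)\le e^{\dist(\tau,i)}$, and $|\vartheta(\tau)|\ll\hgt(\tau)^{1/4}$ because $\theta$ is holomorphic at the cusps.

\item There is a finite union $\mathcal F$ of translates of the standard fundamental domain of $\SL(2,\Z)$ which meets every $\Gamma$-orbit. For $\tau\in\mathcal F$ we have $\dist(\tau,i)\le\log\hgt(\tau)+O(1)$.
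\end{itemize}

For an odd prime $p$, let $\mathcal V_p$ be the space of functions $F:\F_p^2\setminus\{0\}\to\mathbb{C}$ such that $F(aw)=(\frac ap)F(w)$ for all $a\in\F_p^\times$.

\begin{lemma}\label{Phi}
For every odd prime $p$ and $\tau\in\mathbb{H}$ there is $\Phi_{p,\tau}\in\mathcal V_p$ such that
$$
\vartheta\big((g\tau)/p\big)=\mathfrak j(g,\tau)\,\Phi_{p,\tau}(w)
$$
whenever $g\in\Gamma$ has top row congruent to $w$ modulo $p$. If $p\le2P$, then $\tau\mapsto\Phi_{p,\tau}(w)$ has Lipschitz constant $O(P^{1/2})$ on the ball $\dist(\tau,i)\le\log P+O(1)$.
\end{lemma}

\begin{proof}
Put $\Phi(g):=\vartheta((g\tau)/p)/\mathfrak j(g,\tau)$. Suppose that the top row of $g'\in\Gamma$ is a multiple of that of $g$ modulo $p$. Then $\sigma:=g'g^{-1}=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ has $p\mid b$, and the multiplier is $a$. The matrix $\sigma':=\left(\begin{smallmatrix}a&b/p\\pc&d\end{smallmatrix}\right)$ lies in $\Gamma$, and for all $\tau'$,
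$$
(\sigma\tau')/p=\sigma'(\tau'/p),\qquad \mathfrak j(\sigma',\tau'/p)=\Big(\frac dp\Big)\mathfrak j(\sigma,\tau').
$$
Take $\tau'=g\tau$. As $ad\equiv1\pmod p$, the cocycle relation gives $\Phi(g')=(\frac ap)\Phi(g)$. This proves the first claim.

As a function of $\tau$, the quantity $(\Im\tau)^{-1/4}\Phi(g)$ is holomorphic. On the given ball enlarged by one, $|\Phi(g)|\ll(p\hgt(\tau))^{1/4}\ll P^{1/2}$. Cauchy's estimate gives the second claim.
\end{proof}

For each positive integer $m$, fix $g_m\in\Gamma$ and $\tau_m\in\mathcal F$ with $\zeta/m=g_m\tau_m$. Let $w(m)$ be the top row of $g_m$, a primitive integer vector.

\begin{lemma}\label{cocycle}
Let $2\le P\le H^{1/4}$ and $qm\le2H$, and suppose that $\zeta/m$ and $\zeta/qm$ have height at most $P$. Then $H^{1/3}\le|w(m)|\le H^5$. Moreover there is an integer matrix $\gamma$, with determinant $q$ and entries $O(P\sqrt q)$, such that $w(m)\gamma=q\,w(qm)$.
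\end{lemma}

\begin{proof}
If $w(m)=(a,b)$, then $|a\tau_m+b|^2/\Im\tau_m=|\zeta|^2/(my)$. The left side is within a factor $O(P)$ of $a^2+b^2$, so the first claim follows from (\ref{hyp}). Next put $\gamma:=g_m^{-1}\diag(q,1)g_{qm}$. Then $w(m)\gamma=qw(qm)$ and $\gamma\tau_{qm}=\tau_m$. Hence the sum of the squares of the entries of $\gamma$ is $2q\cosh\dist(i,\gamma i)\ll qP^2$.
\end{proof}

\section{Non-escape of Mass}\label{escape}

Our final saving is a small power of $L$, so we cannot afford to lose a logarithm in the cusp. We therefore use Hooley's function $\Delta(n)$, the largest number of divisors of $n$ in an interval $(e^u,e^{u+1}]$. It satisfies $\Delta(mn)\le\sigma_0(m)\Delta(n)$, where $\sigma_0$ is the divisor function.

Let $a\neq0$ and $b$ be coprime integers of size at most $T^C$, and suppose $ai+b\ne0$ for all integers $|i|\le T$. The theorem of Nair and Tenenbaum \cite{NT} (see also \cite[Theorem 1]{Hen}), applied to a linear polynomial, gives
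\begin{equation}\label{NT}
\sum_{|i|\le T}\Delta(|ai+b|)\ll_C\frac{|a|}{\varphi(|a|)}\frac{T}{\log T}\sum_{n\le 3T}\frac{\Delta(n)}n\ll_C T(\log\log T)^4 .
\end{equation}
The last step uses the bound $\sum_{n\le x}\Delta(n)\ll x(\log\log x)^{11/4}$ of Koukoulopoulos and Tao \cite{KT}.

\begin{lemma}\label{cusp}
For $H^{1-\kappa/4}\le X\le2H$ and $Y\ge1$,
$$
|\{X<m\le2X:\hgt(\zeta/m)>Y\}|\ll X(\log L)^5Y^{-1/3}.
$$
\end{lemma}

\begin{proof}
The lattice $y^{-1/2}(\Z\zeta+\Z)\subset\mathbb{C}$ has covolume one. Its shortest non-zero vector has length $\lambda=\hgt(\zeta)^{-1/2}\ge H^{-(1-\kappa)/2}$. For $v=y^{-1/2}(c\zeta+n)$ write $n(v):=n$. By (\ref{hyp}), if $0<|v|\ll H^{1/2}$ then $0<|n(v)|\le H^{O(1)}$.

Put $R:=(2X/Y)^{1/2}$. By (\ref{height}), each $m$ being counted divides $n(v)$ for some $v$ with $0<|v|\le R$. So the count is at most
$$
\sum_{0<|v|\le R}\Delta(|n(v)|).
$$
This sum has $O(R^2+R/\lambda)=O(XY^{-1/2})$ terms. If $Y>H^{\kappa/4}$, the divisor bound finishes the proof.

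Suppose $Y\le H^{\kappa/4}$, so that $R\lambda\ge H^{\kappa/4}$. Take a reduced basis $v_1,v_2$. Our vectors have the form $iv_1+jv_2$ with $|i|\le T_1\asymp R/\lambda$ and $|j|\le T_2\asymp R\lambda$. All vectors in this box have length $O(R)$, and $T_1\gg H^{1/4}$. The integers $n_1:=n(v_1)$ and $n_2:=n(v_2)$ are non-zero, coprime and of size $H^{O(1)}$.

The terms with $j=0$ contribute $O(H^{\kappa/4}T_1)=O(R^2)$. For $j\ne0$ we take out the factor $(j,n_1)$ from $in_1+jn_2$ and apply (\ref{NT}). These terms contribute
$$
\ll T_1(\log L)^4\sum_{0<|j|\le T_2}\sigma_0\big((j,n_1)\big)\ll T_1T_2(\log L)^4\sum_{d\mid n_1}\frac1d\ll R^2(\log L)^5 .
$$
As $R^2=2X/Y$, the lemma follows.
\end{proof}

\section{Expansion Modulo Many Primes}\label{expansion}

Call three invertible $2\times2$ matrices $\gamma_1,\gamma_2,\gamma_3$ over a field \textit{aligned} if $v\gamma_1,v\gamma_2,v\gamma_3$ are proportional for some non-zero vector $v$ over the algebraic closure. Let $\gamma^*$ denote the adjugate of $\gamma$, and put $A=\gamma_2\gamma_1^*$ and $B=\gamma_3\gamma_1^*$. Alignment means that $A$ and $B$ have a common eigenvector. Putting $A$ in Jordan form shows that this is equivalent to
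\begin{equation}\label{commutator}
\det(AB-BA)=0 .
\end{equation}
We first show that the matrices of Lemma \ref{cocycle} are seldom aligned.

\begin{lemma}\label{aligned}
Let $X\ge2$ and let $w\in\Z^2$ be primitive with $|w|\ge100X^2$. Let $\mathcal G$ be a set of integer matrices with entries of size at most $X$, whose determinants are distinct primes, and such that $w\gamma\equiv0\pmod{\det\gamma}$ for all $\gamma\in\mathcal G$. If $\gamma_1,\gamma_2\in\mathcal G$ are distinct, then $\gamma_1,\gamma_2,\gamma$ are aligned for only $O(X\log|w|)$ elements $\gamma\in\mathcal G$.
\end{lemma}

\begin{proof}
The matrix $A=\gamma_2\gamma_1^*$ is not scalar, since its determinant is not a square. So it has at most two eigenlines. A rational eigenline is spanned by a primitive vector of length less than $100X^2$, so $w$ is not an eigenvector. Fix an eigenvector $v$. We count the primes $q=\det\gamma$ for which $v\gamma$ is proportional to $v\gamma_1$.

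Suppose that the line of $v$ is irrational. Then $\gamma$ satisfies the same condition for the Galois conjugate of $v$. The two conditions define a plane of matrices, which is spanned by $\gamma_1$ and $\gamma_2$. Let $\sigma_1,\sigma_2$ be a basis for the integer matrices in this plane, and write $\gamma=a_1\sigma_1+a_2\sigma_2$. Since $q^2\nmid\det\gamma$, the prime $q$ does not divide both $a_1$ and $a_2$. Hence $q\mid\det(w\sigma_1,w\sigma_2)$, and so $q$ divides the non-zero integer $\det(w\gamma_1,w\gamma_2)$. This leaves $O(\log|w|)$ primes.

Now suppose that $v$ is a primitive integer vector, and let $v'$ be a primitive vector proportional to $v\gamma_1$. Then $v\gamma=av'$ with $a\in\Z$, and $a\mid q$ because $qv=av'\gamma^*$. If $a=\pm q$, then $v$ and $w$ both lie in the kernel of $\gamma$ modulo $q$, which is a line. Thus $q$ divides $\det(v,w)\ne0$, and again there are $O(\log|w|)$ primes.

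If $a=\pm1$, the first column $u$ of $\gamma$ satisfies $v\cdot u=\pm v_1'$. There are $O(X)$ such columns. For each of them $q$ divides $w\cdot u$, which is non-zero because $w$ is primitive and $0<|u|<|w|$. This gives $O(X\log|w|)$ primes.
\end{proof}

For a finite list $S$ of elements of $\GL(2,\F_p)$, define
$$
\mathcal A_SF(w):=\frac1{|S|}\sum_{\gamma\in S}F(w\gamma).
$$
This operator acts on $\mathcal V_p$, and on the space $\mathcal V_p^0$ of mean zero functions on the projective line $\mathbb{P}^1(\F_p)$. We give both spaces the $L^2$ norm of the uniform probability measure.

\begin{lemma}\label{gap}
There is an absolute constant $0<\delta<\frac1{10}$ such that the following holds for all large primes $p$. If $|S|\ge p^{1/20}$ and no three members of $S$ are aligned, then $\mathcal A_S$ has norm at most $p^{-\delta}$ on $\mathcal V_p$ and on $\mathcal V_p^0$.
\end{lemma}

\begin{proof}
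We use the flattening lemma of Bourgain and Gamburd \cite[Proposition 2]{BG}. It states that for $0<t<\frac34$ there is $\epsilon>0$ such that, for large $p$, a symmetric probability measure $\nu$ on $\SL(2,\F_p)$ satisfies $\|\nu*\nu\|_{\ell^2}<p^{-\epsilon}\|\nu\|_{\ell^2}$ provided that $\|\nu\|_\infty<p^{-t}$, that $\|\nu\|_{\ell^2}>p^{-3/2+t}$, and that $\nu*\nu$ gives mass less than $p^{-t}$ to every proper subgroup.

First let $\mu$ be the uniform measure on a list of at least $p^{1/40}$ elements of $\SL(2,\F_p)$, no three aligned. By Dickson's classification, every proper subgroup has a subgroup of index at most $60$ with a common eigenvector over $\overline{\F}_p$. So each coset of a proper subgroup has $\mu$-mass at most $120p^{-1/40}$. The same bound holds for all convolution powers of $\nu:=\check\mu*\mu$, where $\check\mu(g)=\mu(g^{-1})$.

Taking $t=1/50$ and iterating, we find $r=O(1)$ with $\|\nu^{*r}\|_{\ell^2}\le p^{-3/2+t}$. A non-trivial irreducible representation $\pi$ has dimension at least $(p-1)/2$, so Plancherel's formula gives
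$$
\tfrac{p-1}2\|\pi(\mu)\|^{4r}\le p^3\|\nu^{*r}\|_{\ell^2}^2\le p^{2t}.
$$
Thus $\|\pi(\mu)\|\le p^{-\delta'}$ for an absolute $\delta'>0$. Neither $\mathcal V_p$ nor $\mathcal V^0_p$ contains the trivial representation, because $\SL(2,\F_p)$ is transitive on non-zero vectors.

In general, write each $\gamma\in S$ as $a\sigma\diag(1,d)$, where $a\in\F_p^\times$, $\sigma\in\SL(2,\F_p)$, and $d$ is $1$ or a fixed non-residue. Split $S$ into four classes according to $d$ and $(\frac ap)$. Within a class no three of the $\sigma$ are aligned, so the bound above applies to each class with at least $|S|^{1/2}$ members. The other classes contribute at most $4|S|^{-1/2}$ to the norm.
\end{proof}

We now fix the parameters
$$
J:=\lceil8/\delta\rceil,\qquad\Lambda:=L^{1/(40J)},\qquad\eta:=\Lambda^{-1/2},
$$
and for $1\le j\le J$ we let $\mathcal Q_j$ be the set of primes $q$ with $\Lambda^{10j}<\log q\le\Lambda^{10j+1}$. All these primes are at most $\exp(\sqrt L)$. For the rest of this section fix $P$ with
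$$
\Lambda\le\log P\le\Lambda^2,
$$
and let $\E_p$ denote the average over primes $p\in(P,2P]$. Note that any fixed power of $L$ is $P^{o(1)}$.

For $0\le j\le J$, call a positive integer $m\le2H$ \textit{$j$-regular} if $m=q_{j+1}\cdots q_Jm'$ with $q_i\in\mathcal Q_i$ and
$$
\hgt\big(\zeta/(q_{i+1}\cdots q_Jm')\big)\le P\qquad\text{for all } j\le i\le J .
$$
In particular $\hgt(\zeta/m)\le P$. Every $(j-1)$-regular integer is the product of a prime in $\mathcal Q_j$ and a $j$-regular integer. For a set $E$ of positive integers, put $\mass(E):=\sum_{m\in E}1/m$.

\begin{proposition}\label{deviation}
For each prime $p\in(P,2P]$ let $F_p\in\mathcal V_p$ satisfy $|F_p|\le1$. The set $E$ of $0$-regular $m$ with $\Re\E_pF_p(w(m))\ge\eta$ has $\mass(E)\le\exp(-\Lambda^9)$.
\end{proposition}

This bound is smaller than every fixed power of $1/P$, which will allow a union bound in \S\ref{completing}. The next lemma removes one prime factor. Let $\mathcal M_j$ be the set of matrices $\gamma/q$, where $q\in\mathcal Q_j$ and $\gamma$ is an integer matrix with determinant $q$ and entries of size at most $q$. These matrices are invertible modulo each $p\in(P,2P]$, and
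\begin{equation}\label{Mj}
|\mathcal M_j|\le\exp(5\Lambda^{10j+1}).
\end{equation}

\begin{lemma}\label{rich}
Let $1\le j\le J$ and let $E$ be a set of $(j-1)$-regular integers. There is a set $E^*$ of $j$-regular integers with
$$
\mass(E)\le L\,\mass(E^*)+\exp(-\Lambda^{10j}/5),
$$
such that for each $m\in E^*$ there is a non-empty $S\subset\mathcal M_j$ with the following properties.
\begin{enumerate}[(i)]
\item For each $\gamma\in S$ we have $w(m)\gamma=w(m')$ for some $m'\in E$.
\item For all but a proportion $P^{-1/2}$ of the primes $p\in(P,2P]$, the operator $\mathcal A_S$ has norm at most $P^{-\delta}$ on $\mathcal V_p$ and on $\mathcal V_p^0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E^*$ consist of those $j$-regular $m$ such that, for some power of two $Q$, at least $Q^{3/4}$ primes $q\in\mathcal Q_j\cap(Q,2Q]$ have $qm\in E$. We have
$$
\mass(E)\le\sum_{m\ j\text{-regular}}\frac1m\sum_{q\in\mathcal Q_j,\ qm\in E}\frac1q .
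$$
The inner sum is always at most $L$, and it is $O(\exp(-\Lambda^{10j}/4))$ when $m\notin E^*$. This gives the stated inequality.

Let $m\in E^*$. Lemma \ref{cocycle} provides a set $\mathcal G$ of at least $Q^{3/4}$ matrices, to which Lemma \ref{aligned} applies with $w=w(m)$ and $X\asymp P\sqrt Q$. Put $k_0:=\lceil P^{1/10}\rceil$. Since $Q\ge P^{100}$, we have $k_0^2XL=o(Q^{3/4})$. We may therefore choose $k_0$ members of $\mathcal G$ greedily so that no three are aligned over $\mathbb{Q}$. Divide each by its determinant to obtain $S\subset\mathcal M_j$. Then (i) holds.

For each triple of the chosen matrices, the left side of (\ref{commutator}) is a non-zero integer of size $O(X^8)$. Only $O(k_0^3L)$ primes divide one of these integers. Lemma \ref{gap} applies to all other $p\in(P,2P]$, which gives (ii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{deviation}]
For $1\le j\le J$ put $\epsilon_j:=P^{-(j+1)\delta/4}$, and let $\rho_1:=\eta/4$ and $\rho_j:=\rho_{j-1}^2/2$ for $j\ge2$. Then $\rho_j=P^{-o(1)}$. A \textit{$j$-family} is a collection of sets $A_p\subset\mathbb{P}^1(\F_p)$, one for each prime $p\in(P,2P]$, each of density at most $\epsilon_j$. It \textit{captures} $m$ if the line of $w(m)$ lies in $A_p$ for a proportion at least $\rho_j$ of these primes.

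Let $\mu_j$ be the largest $\mass$-mass of a set of $j$-regular integers captured by one $j$-family. Let $\mu_0$ be the supremum of $\mass(E)$ over the sets $E$ in the proposition. Since $\epsilon_J<P^{-2}$, the sets in a $J$-family are empty, and so $\mu_J=0$. We claim that
\begin{equation}\label{recursion}
\mu_{j-1}\le\exp(\Lambda^{10j+6})\mu_j+\exp(-\Lambda^{10j}/5)\qquad(1\le j\le J).
\end{equation}
Downward induction then gives $\mu_j\le\exp(-\Lambda^{10j+9})$, and the case $j=0$ is the proposition.

\medskip
\textit{The case $j=1$.} Let $E$ be as in the proposition and put $k:=\lceil\Lambda^4\rceil$. For $\boldsymbol\gamma=(\gamma_1,\dots,\gamma_k)\in\mathcal M_1^k$ define
$$
B_p(\boldsymbol\gamma):=\Big\{w\in\mathbb{P}^1(\F_p):\Big|\frac1k\sum_{i=1}^kF_p(w\gamma_i)\Big|\ge\frac\eta2\Big\}.
$$
The absolute value does not depend on the representative of $w$. Replacing each set of density greater than $\epsilon_1$ by the empty set, we obtain a $1$-family which depends only on $(F_p)$ and $\boldsymbol\gamma$. We show that each $m\in E^*$ is captured by one of these families. Lemma \ref{rich} and (\ref{Mj}) then give (\ref{recursion}).

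Take the set $S$ attached to $m$, and choose $\gamma_1,\dots,\gamma_k$ independently and uniformly from $S$. By (i), for every choice, $w(m)\in B_p(\boldsymbol\gamma)$ for a proportion at least $\eta/2$ of the primes. Let $p$ satisfy the bound in (ii). By Chebyshev's inequality, $|\mathcal A_SF_p|\le\eta/4$ outside a set of density $16\eta^{-2}P^{-2\delta}$. Applying Hoeffding's inequality at each remaining point shows that the expected density of $B_p(\boldsymbol\gamma)$ is at most
$$
16\eta^{-2}P^{-2\delta}+4\exp(-k\eta^2/64)\le P^{-\delta}.
$$
By Markov's inequality, the expected proportion of primes whose set is replaced is at most $P^{-\delta/2}+P^{-1/2}<\eta/4$. So some choice of $\boldsymbol\gamma$ captures $m$.

\medskip
\textit{The case $j\ge2$.} Let $E$ be the set of $(j-1)$-regular integers captured by a $(j-1)$-family $(A_p)$. For $\gamma,\gamma'\in\mathcal M_j$ define
$$
B_p(\gamma,\gamma'):=A_p\gamma^{-1}\cap A_p\gamma'^{-1},
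$$
and form a $j$-family by replacing the sets of density greater than $\epsilon_j$ by the empty set. Again it suffices to show that each $m\in E^*$ is captured by one of these families.

Choose $\gamma,\gamma'\in S$ and $p$ independently and uniformly. By (i) and the Cauchy--Schwarz inequality, $w(m)\in B_p(\gamma,\gamma')$ with probability at least $\rho_{j-1}^2$. If $p$ satisfies the bound in (ii), the expected density of $B_p(\gamma,\gamma')$ is
$$
\|\mathcal A_S1_{A_p}\|_2^2\le\epsilon_{j-1}^2+P^{-2\delta}\epsilon_{j-1}\le2P^{-\delta/4}\epsilon_j .
$$
The probability that the set is replaced is thus at most $2P^{-\delta/4}+P^{-1/2}<\rho_{j-1}^2/2$. So some pair $\gamma,\gamma'$ captures $m$, and (\ref{recursion}) follows.
\end{proof}

\section{Completing the Proof of Theorem \ref{theta}}\label{completing}

\begin{proof}[Proof of Theorem \ref{theta}]
Put $B:=\Lambda^{1/4}$. For $Z\in\mathbb{C}$ let $Z^\flat$ be the nearest point to $Z$ in the closed disc of radius $B$ about $0$. The map $Z\mapsto Z^\flat$ is $1$-Lipschitz and commutes with rotations. By Lemma \ref{cusp} and the bound $|\vartheta|\ll\hgt^{1/4}$,
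\begin{equation}\label{tail}
\sum_{h\in I}|\vartheta(\zeta/h)-\vartheta(\zeta/h)^\flat|\ll H(\log L)^5\sum_{Y=2^i\gg B^4}Y^{\frac14-\frac13}\ll H\Lambda^{-1/13}.
\end{equation}
So we may work with $\vartheta^\flat$.

Let $P$ run over the powers of two with $\Lambda\le\log P\le\Lambda^2$, and let $\mathcal P$ be the set of primes in the union of the intervals $(P,2P]$. We use the standard sieve bound that $O(X\log X_1/\log X_2)$ integers up to $X$ have no prime factor in $(X_1,X_2]$, where $2\le X_1\le X_2\le X$. The $h$ with no prime factor in $\mathcal P$ therefore contribute $O(HB/\Lambda)$. Write every other $h$ as $pm$, where $p$ is its least prime factor in $\mathcal P$. These $h$ contribute
\begin{equation}\label{bilinear}
\sum_P\ \sum_{m\le2H/P}\ \sum_{p\in I_{m,P}}e(pm\omega)\,\vartheta(\zeta/pm)^\flat .
\end{equation}
Here $I_{m,P}\subset(P,2P]$ is an interval, since the conditions on $p$ are that $pm\in I$ and that $p$ does not exceed any prime factor of $m$ in $\mathcal P$.

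Fix $P$ and put $X:=2H/P$. We first count the $m\le X$ that are not $0$-regular. Those lacking a prime factor in some $\mathcal Q_j$ number $O(X/\Lambda)$. Each of the others has the form $q_1\cdots q_jm'$ with $0\le j\le J$, $q_i\in\mathcal Q_i$ and $\hgt(\zeta/m')>P$. For $H^{1-\kappa/8}\le X'\le 2H$, a dyadic application of Lemma \ref{cusp} shows that the number of $m'\le X'$ with $\hgt(\zeta/m')>P$ is
$$
\ll X'(\log L)^5P^{-1/3}+H^{1-\kappa/4}\ll X'P^{-1/4}.
$$
Taking $X'=X/(q_1\cdots q_j)$ and summing over the $q_i$ gives $O(XL^JP^{-1/4})$. In all, $O(X/\Lambda)$ integers $m\le X$ are not $0$-regular.

Now let $m$ be $0$-regular. By Lemma \ref{Phi}, the innermost sum in (\ref{bilinear}) has the same absolute value as
$$
\sum_{p\in I_{m,P}}e(pm\omega)\,\Phi_{p,\tau_m}(w(m))^\flat .
$$
Replace $m\omega$ by a point $\omega'$ of a $P^{-2}$-net of $\mathbb{T}$, and $\tau_m$ by a point $\tau$ of a $P^{-1}$-net of the ball of radius $\log P+O(1)$ about $i$. Each term changes by $O(P^{-1/2})$. Both nets may be taken of size $P^{O(1)}$. Hence there are $P^{O(1)}$ families of the form
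$$
F_p=i^rB^{-1}1_{I'}(p)\,e(p\omega')\,\Phi_{p,\tau}^\flat\in\mathcal V_p,
$$
where $0\le r\le3$ and $I'\subset(P,2P]$ is an interval. Apply Proposition \ref{deviation} to each of them. Outside a set of at most $XP^{O(1)}\exp(-\Lambda^9)\ll X/\Lambda$ further values of $m$, the innermost sum in (\ref{bilinear}) is $O(B\eta P/\log P)$.

For the exceptional $m$ we use the trivial bound $O(BP/\log P)$. Thus (\ref{bilinear}) is
$$
\ll HB(\eta+\Lambda^{-1})\sum_P\frac1{\log P}\ll H\Lambda^{-1/4}\log\Lambda .
$$
Together with (\ref{tail}), this proves the theorem with $c_0=1/(520J)$.
\end{proof}

\section{Pair Statistics}\label{pairs}

Let $(x_n)$ be as in Theorem \ref{local}, and put $M:=\sqrt N$ and $\beta:=\alpha^{-2}$, so that $\beta x_n^2=n+b$. Implied constants may now depend on $\alpha$, $b$, the test functions and an arbitrarily small $\varepsilon>0$. We write $\widehat f(\xi)=\int f(t)e(-t\xi)\,dt$. The difference $x_{n'}-x_n$ is close to the integer $\ell$ when $n'+b$ is close to $\beta(x_n+\ell)^2$, so we study the following sum.

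\begin{proposition}\label{smooth}
Let $g\in C_c^\infty(0,\infty)$, $V\in C_c^\infty(\R)$ and the Schwartz function $f$ be real-valued, with $\widehat f$ compactly supported. Put $G(u):=2\beta ug(u)$. Then, as $N\to\infty$,
$$
\frac1N\sum_{n,\ell\ge1}\sum_{n'\in\Z}g\Big(\frac{x_n}M\Big)V\Big(\frac\ell M\Big)f\Big(M\big(n'+b-\beta(x_n+\ell)^2\big)\Big)\to\int_0^\infty G\int_0^\infty V\int_\R f .
$$
\end{proposition}

We begin by reducing this to an exponential sum. By Poisson summation, the sum of the values of $f$ over $n'$ equals
$$
\frac1M\sum_{k\in\Z}\widehat f\Big(-\frac kM\Big)e(\beta k\ell^2+2\beta k\ell x_n).
$$
The term $k=0$ gives the stated limit, and the terms $k$ and $-k$ are complex conjugates. For $k\ge1$, Poisson summation in $n$ and the substitution $n=\beta x^2-b$ give
$$
\sum_ng\Big(\frac{x_n}M\Big)e(2\beta k\ell x_n)=M\sum_{h\in\Z}e(hb)\int G\Big(\frac xM\Big)e(2\beta k\ell x-\beta hx^2)\,dx .
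$$
The integral with $h=0$ is $O(M^{-2})$. For $h\ne0$, complete the square and apply Plancherel's formula with the Fourier transform of $e(-\beta hx^2)$. The integral becomes
$$
\frac{e(-\operatorname{sgn}(h)/8)}{\sqrt{2\beta|h|}}\,e\Big(\frac{\beta k^2\ell^2}h\Big)\Big(G\Big(\frac{k\ell}{hM}\Big)+O\Big(\frac1{|h|M^2}\Big)\Big),
$$
uniformly in $k$ and $\ell$. The errors are summable in $h$ and contribute $O(1/N)$ to the expression in Proposition \ref{smooth}. It is therefore enough to show that
$$
\mathcal E:=\sum_{\ell,k,h\ge1}V\Big(\frac\ell M\Big)\widehat f\Big(-\frac kM\Big)G\Big(\frac{k\ell}{hM}\Big)\frac{e(hb)}{\sqrt h}\,e\Big(\beta\ell^2\frac{k(k+h)}h\Big)=o(M^2).
$$
Smooth partitions of unity in $\ell$ and $k$ express $\mathcal E$ as a sum, over powers of two $D,K\ll M$, of
\begin{equation}\label{block}
\mathcal E(D,K):=H^{-1/2}\sum_{\ell,k,h}W\Big(\frac\ell D,\frac kK,\frac hH\Big)e(hb)\,e\Big(\beta\ell^2\frac{k(k+h)}h\Big),\qquad H:=\frac{DK}M .
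\end{equation}
The weights $W$ are supported in a fixed compact subset of $(0,\infty)^3$, and their derivatives of each order are uniformly bounded. The sum is empty unless $H\gg1$, and always $H\ll\min(D,K)$.

\begin{lemma}\label{weyl}
Each $\ell$ contributes $O(M^\varepsilon K)$ to $\mathcal E(D,K)$.
\end{lemma}

\begin{proof}
This is trivial if $D$, and hence $H$, is bounded. So we may assume that $z:=\beta\ell^2$ exceeds every $h$ in the sum. Let $T_h$ be the sum over $k$ in (\ref{block}). Weyl differencing gives
$$
|T_h|^2\ll K+\sum_{1\le c\ll K}\min\big(K,\|2cz/h\|^{-1}\big).
$$
The multiple $n$ of $h$ nearest to $2cz$ is non-zero. By the divisor bound,
$$
\sum_{h\asymp H}\min\big(K,\|2cz/h\|^{-1}\big)\ll M^\varepsilon\sum_{|n-2cz|\ll H}\min\Big(K,\frac H{|n-2cz|}\Big)\ll M^{2\varepsilon}K .
$$
Hence $\sum_h|T_h|^2\ll M^{2\varepsilon}K^2$, and the Cauchy--Schwarz inequality gives the lemma.
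\end{proof}

We also need the following special case of \cite[Lemma 4.5]{GT}. There is an absolute $C_0$ such that, if $0<4\epsilon\le\rho<\frac12$ and $\|\xi\ell^2\|\le\epsilon$ for at least $\rho T$ integers $1\le\ell\le T$, then
\begin{equation}\label{GT}
\|q\xi\|\ll\epsilon\rho^{-C_0}T^{-2}\quad\text{for some integer }1\le q\ll\rho^{-C_0}.
\end{equation}
Fix $\kappa:=1/(1000(C_0+1))$ and $\iota:=\kappa/10$. By Lemma \ref{weyl}, the terms with $DK\le M^{2-\iota}$ contribute $o(M^2)$ to $\mathcal E$. From now on we assume that $DK>M^{2-\iota}$, so that
$$
M^{1-\iota}\ll D,K,H\ll M .
$$
Call $N$ \textit{major} if there are coprime positive integers $a,q$ with
\begin{equation}\label{major}
q\le M^{1/100},\qquad|\beta-a/q|\le M^{-3+1/100}.
\end{equation}

\begin{lemma}\label{minorlemma}
If $N$ is large and not major, then $\mathcal E(D,K)\ll DK(\log M)^{-c_0}$.
\end{lemma}

\begin{proof}
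Call $\ell\ll M$ \textit{bad} if $\|c\beta\ell^2\|\le M^{\kappa-1}$ for some integer $1\le c\le M^\kappa$. If more than $M^{1-\kappa}$ values were bad, then one $c$ would serve for $M^{1-2\kappa}$ of them. Applying (\ref{GT}) with $\xi=c\beta$ would show that $N$ is major. So, by Lemma \ref{weyl}, the bad $\ell$ contribute $O(M^{1-\kappa+\varepsilon}K)$, which is acceptable.

Fix an $\ell$ that is not bad. Put $z:=\beta\ell^2$ and $y:=H/K^2$, so that $M^{-1-\iota}\ll y\ll M^{-1+\iota}$. In the variables $j:=2k+h$, $s:=h/H$ and $r:=yj^2/(4h)$ we have
$$
\frac{k(k+h)}h=\frac{j^2}{4h}-\frac h4,\qquad\frac kK=\sqrt{rs}-\frac{Hs}{2K}.
$$
The function
$$
W_1(s,r):=s^{1/4}e^{2\pi r}\,W\Big(\frac\ell D,\sqrt{rs}-\frac{Hs}{2K},s\Big)
$$
is supported in a fixed compact subset of $(0,\infty)^2$ and has uniformly bounded derivatives. By Fourier inversion and the symmetry $j\mapsto-j$, the sum over $k$ and $h$ in (\ref{block}) equals
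\begin{equation}\label{inversion}
\frac12\iint\widehat{W_1}(\xi,\lambda)\sum_{h\asymp H}e(h\omega)\Big(\frac Hh\Big)^{1/4}\sum_{j\equiv h\ (2)}e\Big(\frac{j^2\zeta}{4h}\Big)\,d\xi\,d\lambda,
\end{equation}
where $\omega:=b-z/4+\xi/H$ and $\zeta:=z+(\lambda+i)y$. The range $|\lambda|>M^\iota$ is negligible. The sum over $j$ is $\theta(\zeta/h)$ for even $h$, and $\theta(\zeta/4h)-\theta(\zeta/h)$ for odd $h$. We detect the parity of $h$ with $e(h/2)$, and note that $(H/h)^{1/4}\theta(\zeta/h)=K^{1/2}\vartheta(\zeta/h)$. The same identity holds for $\zeta/4$ with an extra factor $\sqrt2$.

Let $|\lambda|\le M^\iota$, and suppose that $\hgt(\zeta)>M^{1-\kappa}$. Then $|c\zeta+d|^2<yM^{\kappa-1}$ for some integers $c\ge1$ and $d$. Taking imaginary parts gives $c\ll M^{(\kappa+\iota)/2}$. Also
$$
|cz+d|\le(2+|\lambda|)|c\zeta+d|\ll M^{\iota+(\kappa+\iota)/2-1}.
$$
This makes $\ell$ bad, a contradiction. So $\zeta$ and $\zeta/4$ have height at most $4M^{1-\kappa}$. They therefore satisfy (\ref{hyp}), with $\kappa/2$ in place of $\kappa$, on each of the $O(1)$ dyadic intervals covering $h\asymp H$.

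By Theorem \ref{theta}, (\ref{inversion}) is $O(K^{1/2}H(\log M)^{-c_0})$. Multiplying by $H^{-1/2}$, summing over $\ell$ and using $H\ll K$ completes the proof.
\end{proof}

\begin{lemma}\label{majorlemma}
If (\ref{major}) holds, then $\mathcal E(D,K)\ll DKq^{-1/3}$.
\end{lemma}

\begin{proof}
Note that $a\ll q$. The phase $(\beta-a/q)\ell^2k(k+h)/h$ and its derivatives in $\ell/D$ and $k/K$ are $O(M^{1/100})$. Absorb it into the weight, and apply Poisson summation to $\ell$ and $k$ modulo $c:=qh$. This gives
\begin{equation}\label{completed}
\mathcal E(D,K)\ll1+\frac{DK}{H^{1/2}}\sum_{h\asymp H}\ \sum_{|s|,|t|\le M^{3/100}}\frac{|C_h(s,t)|}{c^2},
\end{equation}
where
$$
C_h(s,t):=\sum_{k,\ell\bmod c}e\Big(\frac{a\ell^2k(k+h)+sk+t\ell}c\Big).
$$
The Gauss sum over $k$ is $O(c^{1/2}(a\ell^2,c)^{1/2})$, and $(a\ell^2,c)\le(a,h)(\ell^2,c)$. For $d=d_1d_2^2$ with $d_1$ squarefree, put $\psi(d):=d_1^{-1/2}$. Since $d\mid\ell^2$ if and only if $d_1d_2\mid\ell$, we obtain
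\begin{equation}\label{gauss}
|C_h(s,t)|\ll c^{3/2}(a,h)^{1/2}\sum_{d\mid c}\psi(d).
\end{equation}

For $(s,t)=(0,0)$, write $h=h'h''$, where $h'$ is composed of primes dividing $aq$ and $(h'',aq)=1$. As $\sum_d\psi(d)/d$ converges,
$$
\sum_{h\asymp H}(a,h)^{1/2}\sum_{d\mid qh}\psi(d)\ll\sum_{h'}h'^{1/2}\sigma_0(qh')\frac H{h'}\le H\sigma_0(q)\prod_{p\mid aq}(1-p^{-1/2})^{-2}\ll Hq^\varepsilon .
$$
So this frequency contributes $O(DKq^{-1/2+\varepsilon})$ to (\ref{completed}).

For $(s,t)\ne(0,0)$, write $h=h_1h_2h_3$. Here $h_1$ is the product of the primes that divide $h$ exactly once and do not divide $2aq\gcd(s,t)$, and $h_2$ is the squarefull part of $h$. Then $h_3$ divides $2aq\gcd(s,t)$, so $h_3\ll M^{5/100}$. Factor $C_h(s,t)$ by the Chinese remainder theorem. The factor at a prime $p\mid h_1$ has the form
$$
\sum_{k,\ell\bmod p}e\Big(\frac{a'k^2\ell^2+s'k+t'\ell}p\Big),\qquad a'\not\equiv0,\quad(s',t')\not\equiv(0,0).
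$$
The terms with $\ell=0$ give at most $p$. On evaluating the Gauss sum over $k$, the other terms give a number of modulus $\sqrt p$ times $\sum_{\ell\ne0}e\big((t'\ell-s'^2\overline{4a'\ell^2})/p\big)$, where the bar denotes the inverse modulo $p$. This last sum has modulus at most $3\sqrt p$ by Weil's bound \cite{Weil}. So the factor at $p$ has modulus at most $4p$.

Bounding the factor of modulus $c/h_1$ as in (\ref{gauss}), we get
$$
|C_h(s,t)|\ll M^\varepsilon a^{1/2}c^{3/2}h_1^{-1/2}\ll M^{3/100+\varepsilon}c^{3/2}(h_2/H)^{1/2}.
$$
Since $\sum_{h\asymp H}h_2^{1/2}\ll H^{1+\varepsilon}$, the non-zero frequencies contribute $O(DKM^{1/10}H^{-1/2})=O(DKM^{-1/3})$ to (\ref{completed}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{smooth}]
Since $\beta$ is irrational, the denominator $q$ in (\ref{major}) tends to infinity as $N\to\infty$ through major values. Summing Lemmas \ref{minorlemma} and \ref{majorlemma} over the powers of two $D,K\ll M$ gives $\mathcal E=o(M^2)$.
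\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
For $n,\ell\ge1$ and $n'\in\Z$, place a mass $1/N$ at
$$
(u,v,t):=\Big(\frac{x_n}M,\ \frac\ell M,\ M\big(n'+b-\beta(x_n+\ell)^2\big)\Big).
$$
Indicator functions of boxes can be approximated from above and below by the test functions of Proposition \ref{smooth}. So these measures converge vaguely on $(0,\infty)\times[0,\infty)\times\R$ to $2\beta u\,du\,dv\,dt$. Uniformly on compact sets,
$$
\Big(\frac nN,\ \frac{n'}N,\ N(x_{n'}-x_n-\ell)\Big)=\Big(\beta u^2,\ \beta(u+v)^2,\ \frac t{2\beta(u+v)}\Big)+o(1).
$$
The map on the right has Jacobian $2\beta u$, so it carries the limit measure to Lebesgue measure. No pair $n<n'\ll N$ is lost by omitting $\ell\le0$, because $x_{n'}-x_n\gg1/M$. Exchanging $n$ and $n'$ deals with the pairs $n>n'$. This proves the theorem when $I$ and $I'$ are bounded away from $0$.

It remains to control small $n$. Take $s>0$ with $U\subset[-s,s]$. For a set $A$ of positive integers and $x\in\mathbb{T}$, put $Z_A(x):=|\{n\in A:\|x_n-x\|\le s/N\}|$. The number of pairs in $A\times A'$ with $\|x_n-x_{n'}\|\le s/N$ is at most $(N/s)\|Z_A\|_2\|Z_{A'}\|_2$.

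Let $N'\ll N$. By the case already proved, applied at the scale $N'$, only $O(N')$ pairs from $[N',2N')$ have $\|x_n-x_{n'}\|\le2s/N$. Hence $\|Z_{[N',2N')}\|_2\ll(N'/N)^{1/2}$, and summing dyadically gives $\|Z_{[1,N']}\|_2\ll(N'/N)^{1/2}$. The pairs with $\min(n,n')\le\epsilon N$ therefore number $O(\epsilon^{1/2}N)$. Letting $\epsilon\to0$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{iff}]
If $\alpha^2$ is irrational, apply Theorem \ref{local} with $b=0$, $I=I'=[0,1]$ and $U=[-s,s]$. If $\alpha^2=a/q$ with $a,q$ positive integers, then $\alpha\sqrt n$ is an integer whenever $n=aqj^2$. The normalised count in (\ref{PPC}) is then at least $1/(aq)-o(1)$ for every $s>0$. So (\ref{PPC}) fails for $s<1/(2aq)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{variance}]
The mean of $S_N(x,s)$ tends to $s$, and
$$
\int_{\mathbb{T}}S_N(x,s)S_N(x,s')\,dx=\frac1N\sum_{n\le sN}\sum_{n'\le s'N}\max\big(0,1-N\|x_n-x_{n'}\|\big).
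$$
The terms with $n=n'$ contribute $\min(s,s')+o(1)$. By Theorem \ref{local}, the others contribute $ss'+o(1)$.
\end{proof}

\end{document}
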